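\documentclass[titlepage,11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand\bbox{\hfill\quad\rule{4pt}{9pt}\bigbreak}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\step}[2]{\par\bigskip\noindent(#1) {\em #2}\par\bigskip\noindent}

\title{Oriented paths and trees in digraphs\\ with large chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be an oriented tree with $k$ vertices. How large must the chromatic number of a graph be, to ensure that all its
orientations contain $T$? Burr conjectured in 1980 that $2k-2$ is enough. The best general bound so far is $O(k\log k)$, due to Fan, Lu and
Chen, and no linear bound was known even when $T$ is a path. We prove Burr's conjecture for all oriented paths. For arbitrary oriented
trees, we prove that chromatic number $k(\log\log k)^{1/2+o(1)}$ is enough.
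\end{abstract}

\section{Introduction}

Throughout, graphs are finite and have no loops or multiple edges, and a {\em digraph} is an orientation of a graph. The chromatic
number $\chi(G)$ of a digraph $G$ is that of its underlying graph, and a {\em neighbour} is an in-neighbour or an out-neighbour.
A {\em copy} of $H$ in $G$ is an isomorphism from $H$ to a subdigraph of $G$, not necessarily induced, and $G$ {\em contains} $H$ if there is one.
Logarithms are to base two, and $\log^*k$ is the number of times the logarithm must be applied to $k$ to obtain a number at most one.
The constants hidden by $O(\cdot)$ are absolute.

Which digraphs are contained in all digraphs with large enough chromatic number? Only oriented forests are candidates, because of the graphs
of Erd\H{o}s~\cite{erdos} with large girth and chromatic number. Chudnovsky, Scott and Seymour~\cite{css} studied induced copies, in digraphs
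with bounded clique number. They showed that all oriented stars and two orientations of the three-edge path must appear, while the other two
orientations of that path were known to be avoidable. If the copy need not be induced, then every oriented tree appears, and the problem is to
decide how large the chromatic number has to be. Burr~\cite{burr} proposed the following.

\begin{thm}\label{conj}
{\bf Conjecture:} For $k\ge 2$, every digraph with chromatic number at least $2k-2$ contains every oriented tree with $k$ vertices.
\end{thm}

This would be best possible, since a regular tournament with $2k-3$ vertices has no vertex of outdegree $k-1$. For tournaments it is
Sumner's conjecture, proved for large $k$ by K\"uhn, Mycroft and Osthus~\cite{kmo}.

The case of paths has received particular attention. A {\em block} of an oriented path is a maximal directed subpath. For paths with $k$ vertices:
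\begin{itemize}
\item chromatic number $k$ suffices when there is one block, by the Gallai--Roy theorem~\cite{gallai,roy}, and also when there are two blocks
and $k\ge 4$, by a theorem of Addario-Berry, Havet and Thomass\'e~\cite{aht};
\item Bessy, Gon\c{c}alves and Reinald~\cite{bgr} proved \ref{conj} for paths with three blocks, and showed that $(b+3)k/2$ suffices for $b$ blocks;
\item \ref{conj} holds when all blocks have length one, and indeed for all antidirected trees, by recent work of Santos, Stein and Williams and of
Riordan and Scott (see~\cite{flc}).
\end{itemize}
As far as we know, no linear bound has been given for general oriented paths. Our first main result proves the conjecture for them.

\begin{thm}\label{paths}
For $k\ge 2$, every digraph with chromatic number at least $2k-2$ contains every oriented path with $k$ vertices.
\end{thm}

The proof is short, and occupies section 2.

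What about general trees? Burr~\cite{burr} proved a bound of $(k-1)^2$, which was roughly halved by Addario-Berry, Havet, Linhares Sales, Reed and
Thomass\'e~\cite{ahlrt}. Bessy, Gon\c{c}alves and Reinald~\cite{bgr} reduced it to $O(k^{3/2})$, and Fan, Lu and Chen~\cite{flc} to $O(k\log k)$.
The last of these proofs adds one leaf at a time, each time setting aside an ``absorbing'' set with chromatic number $O(\log k)$, and random tournaments
show that such sets cannot be made cheaper. Our second main result gets past this logarithm.

\begin{thm}\label{trees}
There is a constant $c$ such that for all $k\ge 4$, every digraph with chromatic number at least
$$c^{\log^*k}\,k\sqrt{\log\log k}$$
contains every oriented tree with $k$ vertices.
\end{thm}

This is still not linear, and \ref{conj} remains open. We can do better at two opposite extremes. An {\em out-forest} is an oriented forest in which
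all indegrees are at most one, and its {\em roots} are its vertices of indegree zero. An {\em in-forest} is the reverse of an out-forest, and an
{\em arborescence} is a connected out-forest or in-forest.

\begin{thm}\label{extremes}
There is a constant $c$ with the following property. Let $T$ be an oriented tree with $k\ge 4$ vertices, and let $G$ be a digraph. Then $G$ contains $T$ if either
\begin{itemize}
\item $T$ is an arborescence and $\chi(G)\ge c^{\log^*k}k$; or
\item every directed path of $T$ has length at most $k/(\log k)^2$, and $\chi(G)\ge ck$.
\end{itemize}
\end{thm}

We prove \ref{trees} and \ref{extremes} in section 5, by building the tree from three kinds of pieces: large sets of leaves, paths that change direction
next to their point of attachment (section 3), and directed paths (section 4).

\section{Oriented paths}

For $X\subseteq V(G)$ we abbreviate $\chi(G[X])$ to $\chi(X)$, and call $X$ {\em acyclic} if $G[X]$ has no directed cycle. A {\em kernel} of $X$ is a
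stable set $S\subseteq X$ such that every vertex in $X\setminus S$ has an out-neighbour in $S$. Every acyclic set has a kernel: choose a sink, delete it and
its in-neighbours, and repeat.

Let $P$ be an oriented path with vertices $p_0,\ldots,p_m$ in order. An integer $t$ with $0<t<m$ is a {\em turn} if $p_t$ is a source or a sink of $P$.
Let $G$ be a digraph and $K\subseteq V(G)$. For $0\le t\le m$, a vertex $v\notin K$ is {\em $t$-ready for $K$} if there is a copy of the subpath
$p_0\cdots p_t$ that maps $p_t$ to $v$ and maps all its other vertices into $K$. We use the following two facts without further comment:
\begin{itemize}
\item if $v$ is $t$-ready for $K$, then it is $t$-ready for every superset of $K$ not containing $v$;
\item if $t<m$, $u$ is $t$-ready for $K$, and $v\notin K$ is joined to $u$ in the same direction as $p_{t+1}$ is joined to $p_t$, then $v$ is
$(t+1)$-ready for $K\cup\{u\}$.
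\end{itemize}

Deleting kernels one after another is the method used in~\cite{ahlrt} for acyclic digraphs. Within a single block we also keep refilling a maximal acyclic
set, an idea from~\cite{bgr}. The new ingredient is that at a turn, a neighbour in {\em either} direction is useful. This allows us to postpone all
neighbours of the acyclic set left over from earlier blocks, so the sets left over from different blocks have no edges between them.
The following implies \ref{paths}, since $m=k-1$ and $a\ge 1$.

\begin{thm}\label{pathbound}
Let $P$ be an oriented path with $m\ge 1$ edges, whose first block has length $a$. If a digraph $G$ does not contain $P$, then $\chi(G)\le 2m-a$.
\end{thm}
\Proof
Let us call a pair $(K,R)$ of disjoint subsets of $V(G)$ a {\em $t$-pair} if
\begin{itemize}
\item $R$ is acyclic, and every vertex in $R$ is both $t$-ready and $(t-1)$-ready for $K$ (for $t=0$ this means that $R=\emptyset$); and
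\item every vertex not in $K\cup R$ is $t$-ready for $K$ or has a neighbour in $R$.
\end{itemize}
\step{1}{Let $p_t\cdots p_{t+\ell}$ be a block of $P$, and let $(K,R)$ be a $t$-pair. Then there is a $(t+\ell)$-pair $(K^*,R^*)$ with
$\chi(K^*)\le\chi(K)+2\ell$, and with $\chi(K^*)\le \chi(K)+\ell$ if $R=\emptyset$.}%
By reversing all edges of both $G$ and $P$ if necessary, we may assume that the block is directed from $p_{t+\ell}$ to $p_t$. Thus if $t>0$ then
$p_{t-1}\to p_t$.

For $0\le j<\ell$ in turn, let $R_j$ be a kernel of $R\setminus(R_0\cup\cdots\cup R_{j-1})$. Let $K_0=K\cup R_0\cup\cdots\cup R_{\ell-1}$ and
$R'=R\setminus K_0$. By induction on $j$, for $0\le j\le \ell$ every vertex of $R\setminus(R_0\cup\cdots\cup R_{j-1})$ is $(t+j)$-ready for
$K\cup R_0\cup\cdots\cup R_{j-1}$. Hence every vertex in $R'$ is $(t+\ell)$-ready and $(t+\ell-1)$-ready for $K_0$.

Let $X$ be the set of vertices not in $K\cup R$ that have no neighbour in $R'$. We claim that each $v\in X$ is $t$-ready or $(t+1)$-ready for $K_0$.
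If $v$ is not $t$-ready for $K$, then it has a neighbour $u\in R\setminus R'\subseteq K_0$. If $u\to v$, then $v$ is $t$-ready for $K_0$, because $u$ is
$(t-1)$-ready for $K$. If $v\to u$, then $v$ is $(t+1)$-ready for $K_0$, because $u$ is $t$-ready for $K$. This proves the claim.

Let $Y_0=\emptyset$. For $j=0,\ldots,\ell-1$ we proceed as follows, given $K_j$ and an acyclic set $Y_j\subseteq X\setminus K_j$ of vertices that are
$(t+j)$-ready for $K_j$. Extend $Y_j$ to a maximal acyclic set $Y_j'\subseteq X\setminus K_j$ of vertices that are $(t+j)$-ready for $K_j$. Let $S_j$
be a kernel of $Y_j'$, and put $K_{j+1}=K_j\cup S_j$ and $Y_{j+1}=Y_j'\setminus S_j$.

Every vertex not in $K_{j+1}$ with an out-neighbour in $S_j$ is $(t+j+1)$-ready for $K_{j+1}$. In particular, the vertices of $Y_{j+1}$ are both
$(t+j+1)$-ready and $(t+j)$-ready for $K_{j+1}$, so the process can continue.

We show by induction on $j$ that every $v\in X\setminus(K_{j+1}\cup Y_{j+1})$ is $(t+j+1)$-ready for $K_{j+1}$ or has an out-neighbour in $Y_{j+1}$.
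This holds if $v$ has an out-neighbour in $Y_j'=S_j\cup Y_{j+1}$, so suppose it has none. Then $Y_j'\cup\{v\}$ is acyclic, and so $v$ is not
$(t+j)$-ready for $K_j$. If $j>0$ this contradicts the inductive hypothesis. If $j=0$ then $v$ is $(t+1)$-ready for $K_0$ by the claim above, as required.

There are no edges between $R'$ and $Y_\ell\subseteq X$, so $R'\cup Y_\ell$ is acyclic. It follows that $(K_\ell,R'\cup Y_\ell)$ is a $(t+\ell)$-pair.
Finally, $K_\ell\setminus K$ is the union of the $2\ell$ stable sets $R_j,S_j$, and all the sets $R_j$ are empty if $R$ is. This proves (1).

\bigskip

Starting with the $0$-pair $(\emptyset,\emptyset)$ and applying (1) to each block, we obtain an $m$-pair $(K,R)$ with $\chi(K)\le 2m-a$. No vertex is
$m$-ready for $K$, since $G$ does not contain $P$. Thus $R=\emptyset$, and therefore $K=V(G)$. This proves \ref{pathbound}.~\bbox

\section{Paths with a turn next to one end}

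The acyclic set $R$ above may have large chromatic number. That does no harm for one path, but we cannot afford such a set for every path of a tree.
In this section we remove it, at the cost of a constant factor. We need three standard facts:
\begin{itemize}
\item if all outdegrees in $G$ are at most $d$, then $\chi(G)\le 2d+1$, since its underlying graph is $2d$-degenerate;
\item if $G$ has no directed path of length $h$, then $\chi(G)\le h$ \cite{gallai,roy};
\item if $G$ is strongly connected and has more than one vertex, then it has a directed cycle of length at least $\chi(G)$ (Bondy~\cite{bondy}).
\end{itemize}
The next proof uses shortest long cycles together with Bondy's theorem, a combination that also appears in~\cite{aht}.

\begin{thm}\label{dominate}
Let $h\ge 1$ be an integer. Every digraph $G$ has a set $K\subseteq V(G)$ with $\chi(K)\le 2h+1$, such that every vertex not in $K$ has a neighbour that
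is the first vertex of a directed path of length $h$ in $G[K]$.
\end{thm}
\Proof
For $K\subseteq V(G)$, let $H(K)$ be the set of first vertices of directed paths of length $h$ in $G[K]$. Say a directed cycle $C$ is {\em long} if its
length is more than $h$, and {\em tidy} if all outdegrees in $G[V(C)]$ are at most $h$. A shortest long cycle $C$ of an induced subdigraph is tidy.
Indeed, if $u\to v$ is a chord of $C$, then this chord and the path of $C$ from $v$ to $u$ form a shorter directed cycle, and so $v$ is one of the $h-1$
vertices preceding $u$ on $C$.

Choose a maximal collection of disjoint tidy long cycles with no edges between them, and let $K_0$ be the union of their vertex sets. Then
$\chi(K_0)\le 2h+1$ and $H(K_0)=K_0$. Let $X$ be the set of vertices not in $K_0$ and with no neighbour in $K_0$. By maximality $G[X]$ has no long cycle.
So by Bondy's theorem, all its strongly connected subdigraphs have chromatic number at most $h$.

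We grow a set $K_1\subseteq X$, initially empty. Let $U$ be the set of vertices in $X\setminus K_1$ with no out-neighbour in $H(K_1)$. If $U\ne\emptyset$,
add to $K_1$ a strong component of $G[U]$ that has no edge directed to the rest of $U$; then recompute $U$ and repeat. At the end, every vertex in
$X\setminus K_1$ has an out-neighbour in $H(K_1)$.

Since $U$ only shrinks, no edge is directed from one of the chosen components to a later one. Consequently, whether a vertex belongs to $H(K_1)$ is
settled when its component is added. By the definition of $U$, no edge is directed from a later component to a vertex of $H(K_1)$ in an earlier one. Thus
every edge of $G[H(K_1)]$ lies within one of the components, and so $\chi(H(K_1))\le h$. Also $\chi(K_1\setminus H(K_1))\le h$ by the Gallai--Roy
theorem. There are no edges between $K_0$ and $K_1$, so $K_0\cup K_1$ has the required properties. This proves \ref{dominate}.~\bbox

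\begin{thm}\label{turn}
Let $P$ be an oriented path with vertices $p_0,\ldots,p_m$ in order, where $m-1$ is a turn. Every digraph $G$ has a set $K\subseteq V(G)$ with $\chi(K)\le 4m$,
such that every vertex not in $K$ is $(m-1)$-ready or $m$-ready for $K$.
\end{thm}
\Proof
We prove by induction that if $t$ is zero or a turn, there is a set $K$ with $\chi(K)\le 4t$ such that every vertex not in $K$ is $t$-ready or
$(t+1)$-ready for $K$. For $t=0$ take $K=\emptyset$. Suppose that $K$ works for $t<m-1$, and let $t+\ell$ be the next turn. We may assume that the block
$p_t\cdots p_{t+\ell}$ is directed from $p_{t+\ell}$ to $p_t$, and so $p_{t+\ell}\to p_{t+\ell+1}$.

Partition $V(G)\setminus K$ into $X_0,X_1$, where the vertices in $X_i$ are $(t+i)$-ready for $K$. Let $i\in\{0,1\}$ and $h=\ell-i$. If $h=0$, the vertices
in $X_i$ are already $(t+\ell)$-ready, and we put $K_i=\emptyset$. Otherwise, let $K_i$ be given by \ref{dominate} applied to $G[X_i]$. Each
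$v\in X_i\setminus K_i$ is then adjacent to the first vertex of a directed path $u_0\to\cdots\to u_h$ of $G[K_i]$.
\begin{itemize}
\item If $v\to u_0$, then $v$ is $(t+\ell)$-ready for $K\cup K_i$, because $u_{h-1}$ is $(t+i)$-ready for $K$.
\item If $u_0\to v$, then $v$ is $(t+\ell+1)$-ready for $K\cup K_i$, because $u_h$ is $(t+i)$-ready for $K$.
\end{itemize}
Since $\chi(K_0)+\chi(K_1)\le(2\ell+1)+(2\ell-1)$, the set $K\cup K_0\cup K_1$ works for $t+\ell$. This proves \ref{turn}.~\bbox

\section{Directed paths}

If a directed path has to start at a given vertex, the in-neighbours of that vertex are of no help, and we need another method.
Let $m\ge 1$ be an integer and $v\in X\subseteq V(G)$. We say $v$ is {\em $m$-secure in $X$} if for every $S\subseteq X\setminus\{v\}$ with $|S|\le m$,
there is a directed path of length $m$ in $G[X\setminus S]$ with first vertex $v$. Such a vertex is also $m$-secure in every superset of $X$.

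Let $g(m)$ be the maximum chromatic number of a digraph $G$ in which no vertex is $m$-secure in $V(G)$. Then $1\le g(m)\le 4m^2$. To see the upper bound,
let $X_0=V(G)$, and let $X_{i+1}$ be the set of vertices in $X_i$ with at least $2m$ out-neighbours in $X_i$. Then $\chi(X_i\setminus X_{i+1})<4m$.
Every vertex in $X_m$ is $m$-secure, since we can choose a path greedily through $X_{m-1},\ldots,X_0$.

We will show that $g$ is nearly linear, by bounding $g(m)$ in terms of $g(O(\log m))$. We begin with a fractional statement. In it, $x(v)$ measures how
far $v$ is set aside for use in paths, and $z(v)$ measures how far its in-neighbours may rely on it.

\begin{thm}\label{weights}
Let $G$ be a digraph, $U\subseteq V(G)$, $m\ge 1$ an integer and $\mu,\kappa\ge 0$. Let $x(v),z(v)\in\{0,1\}$ be given for each $v\notin U$. Then we can
choose $x(v),z(v)\in[0,1]$ for $v\in U$ such that, writing
$$a(v)=\sum_{u:\,v\to u}z(u),\qquad b(v)=\sum_{u:\,v\to u}(1-x(u)),$$
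the following hold for each $v\in U$:
\begin{itemize}
\item[{\rm(a)}] if $z(v)>0$, then $a(v)<\mu+3$ and $b(v)<\kappa+3$;
\item[{\rm(b)}] if $a(v)\le\mu$ and $b(v)\le\kappa$, then $x(v)=1$, and either $z(v)=0$ or $v$ is $m$-secure in $\{u:x(u)>0\}$;
\item[{\rm(c)}] if $x(v)>0$ and $z(v)<1$, then $x(v)=1$ and $v$ is not $m$-secure in $\{u:x(u)=1\}$.
\end{itemize}
\end{thm}
\Proof
For real $y$, let $[y]=\min(1,\max(0,y))$. Given any choice of $x,z$, let $p(v)=\max(a(v)-\mu,\,b(v)-\kappa)$. Let $s(v)$ be the maximum of
$\min_{u\in X}x(u)$ over all sets $X$ in which $v$ is $m$-secure, or zero if there is no such set. Both are continuous functions of $x,z$. By Brouwer's
fixed point theorem, we can choose $x,z$ such that for all $v\in U$,
$$x(v)=[2-p(v)],\qquad z(v)=\min\bigl([3-p(v)],\ \max([p(v)],s(v))\bigr).$$
If $z(v)>0$ then $p(v)<3$, which gives (a). If $p(v)\le 0$ then $x(v)=1$ and $z(v)=s(v)$, which gives (b). If $x(v)>0$ then $p(v)<2$, and so
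$z(v)=\max([p(v)],s(v))$. If also $z(v)<1$, then $p(v)<1$ and $s(v)<1$, which gives (c). This proves \ref{weights}.~\bbox

When the outdegrees are bounded, these weights can be rounded. The layering below, and the plan of rounding a Brouwer fixed point by the local lemma,
are taken from Fan, Lu and Chen~\cite{flc}.

We use two tools from probability (see~\cite{alonspencer}). First, a sum of independent $\{0,1\}$-valued random variables with mean $a$ is less than $a/2$
with probability at most $e^{-a/8}$. Second, the local lemma: if each of finitely many events has probability at most $q$ and is mutually independent of
all but at most $D$ of the others, and $eq(D+1)\le 1$, then with positive probability none of them occurs.

\begin{thm}\label{bounded}
Let $d,m,w\ge 1$ be integers, and let $G$ be a digraph with all outdegrees at most $d$. Then there exist $Z\subseteq K\subseteq V(G)$ with
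$\chi(K)\le 2g(m)+O(w+\log(d+1))$, such that
\begin{itemize}
\item every vertex not in $K$ has at least $w$ out-neighbours in $Z$; and
\item every vertex in $Z$ has at least $w$ out-neighbours in $Z$ or is $m$-secure in $K$.
\end{itemize}
\end{thm}
\Proof
Let $\beta=d+1$ and $\mu=2w+32\log\beta$. For each vertex $v$, let $f(v)$ be the sum, over all $j\ge 0$, of $\beta^{-j}$ times the number of directed walks
of length $j$ ending at $v$. This is finite, since there are at most $|V(G)|d^j$ directed walks of length $j$. Moreover $f(v)\ge 1$, and
$$\sum_{u:\,u\to v}f(u)=\beta(f(v)-1)<\beta f(v).$$
Let $L_j=\{v:\beta^j\le f(v)<\beta^{j+1}\}$. It follows that a vertex in $L_j$ has fewer than $\beta^2$ in-neighbours in $L_j$, and none in $L_i$ for
$i\ge j+2$.

We treat the union of the even layers and the union of the odd layers separately, and take the unions of the resulting sets. Thus it suffices to find
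$Z,K$ with $\chi(K)\le g(m)+8\mu+1$, assuming that $V(G)$ has a partition $U_1,\ldots,U_t$ such that
\begin{itemize}
\item all indegrees in each $G[U_i]$ are less than $\beta^2$; and
\item no edge is directed from $U_i$ to $U_j$ when $i<j$.
\end{itemize}
Start with $Z=K=\emptyset$, and do the following for $i=1,\ldots,t$. Apply \ref{weights} to $G_i=G[U_1\cup\cdots\cup U_i]$, with $U=U_i$ and $\kappa=d$,
where outside $U_i$ the functions $x,z$ are the indicator functions of the current sets $K,Z$. Note that $b(v)\le\kappa$ for all $v$. Choose
$Y\subseteq U_i$ at random, including each vertex $v$ independently with probability $z(v)$. For $v\in U_i$, let $n(v)$ be the number of its out-neighbours
in $Z\cup Y$; this has mean $a(v)$. Call $v$ {\em bad} if either $a(v)>\mu$ and $n(v)<\mu/2$, or $a(v)<\mu+3$ and $n(v)>4\mu$.
\step{1}{With positive probability, no vertex in $U_i$ is bad.}%
For each $v$, the first alternative has probability at most $e^{-\mu/8}$. By Markov's inequality applied to $2^{n(v)}$, the second has probability at most
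$e^{\mu+3}2^{-4\mu}\le e^{-\mu/8}$. Whether $v$ is bad depends only on the choices made for its out-neighbours in $U_i$, so this event is mutually
independent of all but at most $d\beta^2\le\beta^3-1$ of the others. Since $2e\cdot e^{-\mu/8}\beta^3\le 1$, the local lemma applies. This proves (1).

\bigskip

Fix an outcome $Y$ of positive probability with no bad vertex. Add $Y$ to $Z$, and add $Y\cup\{v\in U_i:x(v)>0\}$ to $K$. This completes step $i$.

Now consider the final sets $Z,K$. Let $v\in U_i$, and let $x,z$ be the functions used at step $i$. Every directed path starting at $v$ lies in $G_i$, and
in particular $v$ has exactly $n(v)$ out-neighbours in $Z$. If $n(v)<w$, then $a(v)\le\mu$; so by (b), $v\in K$, and either $v\notin Z$ or $v$ is $m$-secure in
$K$. This gives both bullets of the theorem.

If $v\in Z$, then $z(v)>0$, and so $n(v)\le 4\mu$ by (a). Hence $\chi(Z)\le 8\mu+1$. If $v\in K\setminus Z$, then $x(v)>0$ and $z(v)<1$, so (c) applies
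to $v$. It follows that at step $i$ we have $x(u)=1$ for all $u\in (K\setminus Z)\cap V(G_i)$, and hence, by (c) again, that $v$ is not $m$-secure in
$K\setminus Z$. Consequently $\chi(K\setminus Z)\le g(m)$. This proves \ref{bounded}.~\bbox

Next we remove the degree bound. We will apply \ref{weights} without rounding, which means using some vertices without setting them aside. The point is
that these vertices have small outdegree afterwards. From then on they can be handled by \ref{bounded}, so no vertex is used in this way twice.
For real $k\ge 2$, define
$$r(k)=\max\{g(j)/j:1\le j\le 2\lceil\log k\rceil\}.$$
Thus $r$ is nondecreasing and $r(k)\ge 1$.

\begin{thm}\label{forests}
Let $k\ge 2$ and $n,\ell\ge 1$ be integers. Every digraph $G$ has a set $K\subseteq V(G)$ with
$$\chi(K)=O\bigl(r(k)(n+\ell\log k)\bigr)$$
and with the following property. Let $L$ be the set of vertices of $G\setminus K$ that have outdegree at most $k+2$ in $G\setminus K$. Let $F$ be an
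out-forest that is a union of at most $\ell$ edge-disjoint directed paths, and let $S\subseteq V(G)$ satisfy
$$|S|+|E(F)|\le k,\qquad |S\cap(K\cup L)|+|E(F)|\le n.$$
Then every injection from the roots of $F$ into $S\setminus K$ extends to a copy of $F$ in $G$ that maps no other vertex into $S$.
\end{thm}
\Proof
Let $h=\lceil\log k\rceil$ and $N=\ell+\lceil 3n/h\rceil$. We define sets $V(G)=V_0\supseteq\cdots\supseteq V_N$, and subsets $A_i\subseteq V_i$ such that
every vertex in $A_i$ has at most $k+2$ out-neighbours in $V_i$. Let $A_0=\emptyset$, and suppose that $V_{i-1},A_{i-1}$ have been defined.

First apply \ref{bounded} to $G[A_{i-1}]$, with $d=k+2$ and $m=w=2h$, obtaining $Z_i'\subseteq K_i'$. Then apply \ref{weights} to
$G[V_{i-1}\setminus K_i']$, with $U=V_{i-1}\setminus A_{i-1}$, $m=\mu=2h$ and $\kappa=k$, and with $x=z=0$ outside $U$. Let $K_i''=\{v\in U:x(v)>0\}$ and
$Z_i''=\{v\in U:z(v)>0\}$, and put
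$$K_i=K_i'\cup K_i'',\qquad V_i=V_{i-1}\setminus K_i,\qquad A_i=(A_{i-1}\cup Z_i'')\cap V_i,\qquad W_i=K_i\cup Z_i''.$$
Since $x=0$ on $V_i$, (a) shows that every vertex in $Z_i''$ has at most $k+2$ out-neighbours in $V_i$. So $A_i$ has the required property, and the
definition is complete. Let $K=K_1\cup\cdots\cup K_N$.
\step{1}{$\chi(K)=O(r(k)(n+\ell\log k))$. Each $W_i$ is a subset of $K\cup L$, and no vertex belongs to three of $W_1,\ldots,W_N$.}%
By (a), the vertices in $K_i''$ with $z(v)=1$ induce a digraph with all outdegrees at most $2h+2$. By (c), the other vertices in $K_i''$ induce a digraph
with chromatic number at most $g(2h)$. Hence $\chi(K_i)\le 3g(2h)+O(h)=O(r(k)h)$, and the first statement follows. A vertex in $Z_i''$ belongs to $A_j$ for
every $j\ge i$ such that it belongs to $V_j$. So it lies in $K\cup A_N\subseteq K\cup L$, and it does not lie in $Z_j''$ for any $j>i$. Since
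$K_1,\ldots,K_N$ are pairwise disjoint, this proves (1).
\step{2}{Let $1\le i\le N$ and $1\le j\le h$. Let $Q\subseteq V(G)$ with $|Q|+j\le k$ and $|Q\cap W_i|\le h$, and let $v\in Q\cap V_i$. Then $G[V_{i-1}]$
has a directed path of length $j$ that starts at $v$ and has no other vertex in $Q$.}%
Let $x$ be the function used at step $i$, and let
$$B=Z_i'\cup Z_i''\cup\{u\in V_{i-1}\setminus K_i':x(u)<1\}.$$
Then $V_i\subseteq B$. We claim that each $u\in B$ satisfies one of the following:
\begin{itemize}
\item $u$ has at least $k$ out-neighbours in $B$;
\item $u$ has at least $2h$ out-neighbours in $B\cap W_i$;
\item $u$ is $2h$-secure in $K_i$.
\end{itemize}
If $u\in A_{i-1}$, then $u\in Z_i'$ or $u\notin K_i'$, and the claim follows from \ref{bounded}. Otherwise $x(u)<1$ or $z(u)>0$, and it follows from (b).

Now we grow a directed path from $v$, within $B$. While its length is less than $j$, the union of $Q$ and the path has fewer than $k$ vertices, and fewer than
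$2h$ of them are in $W_i$. So if its last vertex $u$ satisfies one of the first two bullets, we can add another vertex of $B$. If $u$ satisfies the third,
we can add all the remaining vertices at once, from $K_i$. This proves (2).

\bigskip

Let $F,S$ and the images of the roots be as in the theorem. Cut $F$ into $q\le \ell+n/h$ edge-disjoint directed paths, each of length between $1$ and $h$.
Order them by the distance of their first vertex from a root, so that each starts at a root or at a vertex of an earlier path, and its other vertices are new.

We consider $i=N,N-1,\ldots,1$ in turn, until all $q$ paths are embedded. Let $Q$ consist of $S$ and the vertices used so far. If $|Q\cap W_i|>h$, we
{\em skip} $i$. Otherwise we embed the next path by (2). This is possible because the images of the roots lie in $V_N$, and vertices chosen at a stage $i'>i$
lie in $V_{i'-1}\subseteq V_i$.

The sets $Q$ increase, and they have at most $n$ vertices in $K\cup L$. So by (1), at most $2n/h$ values of $i$ are skipped. Since $q+2n/h\le N$, all $q$ paths
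are embedded. This proves \ref{forests}.~\bbox

\begin{thm}\label{logstar}
There is a constant $c_0$ such that $r(k)\le c_0^{\log^*k}$ for all $k\ge 2$.
\end{thm}
\Proof
Let $j\ge 1$, and apply \ref{forests} with $k=n=2j+1$ and $\ell=1$. Taking $F$ to be a directed path of length $j$, we see that every vertex not in $K$ is
$j$-secure in $V(G)$. Hence $g(j)\le Cj\,r(2j+1)$ for some constant $C$. Consequently $r(k)\le C\,r(4\lceil\log k\rceil+1)$ for all $k\ge 2$. Applying this
twice gives $r(k)\le C^2r(\log k)$ for all sufficiently large $k$, and the result follows by induction on $\log^*k$. This proves \ref{logstar}.~\bbox

\section{Oriented trees}

Throughout this section $k\ge 4$ is fixed, all trees have at most $k$ vertices, and we write $\ell=\lfloor\log k\rfloor$ and $r=r(k)$. For an oriented
tree $T$, let $u(T)$ be the least integer such that every digraph with chromatic number at least $u(T)$ contains $T$.

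If $T'$ is a subtree of $T$, we say that $T$ {\em costs at most $c$ over $T'$} if every digraph $G$ has a set $K\subseteq V(G)$ with $\chi(K)\le c$, such
that every copy of $T'$ in $G\setminus K$ extends to a copy of $T$ in $G$. This implies that $u(T)\le u(T')+c$. Costs add along a chain of subtrees.

We say $T$ is obtained from $T'$ by adding a {\em tail} of length $m$ if $T=T'\cup P$, where $P=p_0\cdots p_m$ is a path that meets $T'$ exactly in $p_m$, and
$m-1$ is a turn. By {\em adding an out-forest} we mean taking the union with an out-forest that meets $T'$ exactly in its roots, and similarly for in-forests.

\begin{thm}\label{costs}
If $T$ is obtained from $T'$ by adding at most $w$ leaves, each adjacent to a vertex of $T'$, then $T$ costs $O(w+\log k)$ over $T'$. If $T$ is obtained
from $T'$ by adding a tail of length $m$, then $T$ costs $O(m+\log k)$ over $T'$.
\end{thm}
\Proof
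Applying \ref{bounded}, with $m=1$, to the subdigraph induced on the vertices of outdegree at most $k$, we obtain:
\step{1}{For $w\ge 1$, every digraph has a set $K$ with $\chi(K)=O(w+\log k)$, such that every vertex not in $K$ has at least $w$ out-neighbours in $K$ or has
outdegree more than $k$.}%
For the first statement, we may add the new sinks and the new sources separately, so by symmetry we may assume that all the new leaves are sinks. Take $K$ as
in (1), and a copy of $T'$ in $G\setminus K$. First map into $K$ those leaves whose neighbour is mapped to a vertex with at least $w$ out-neighbours in $K$.
The neighbours of the other leaves are mapped to vertices of outdegree more than $k$, so these leaves can then be added greedily.

For the second statement, let the tail be $p_0\cdots p_m$, where we may assume that $p_m\to p_{m-1}$. Let $K_1$ be given by \ref{turn}, and let $X$ be the set
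of vertices that are $(m-1)$-ready for $K_1$. Let $K_2$ be given by (1) applied to $G[X]$ with $w=1$. Take a copy of $T'$ in $G\setminus(K_1\cup K_2)$, mapping
$p_m$ to $v$. If $v$ is $m$-ready for $K_1$, then the copy extends. If not, then $v\in X\setminus K_2$, and so $v$ has an out-neighbour in $X$ that is not used
by the copy. This out-neighbour is $(m-1)$-ready for $K_1$, and again the copy extends. This proves \ref{costs}.~\bbox

\begin{thm}\label{prune}
Every oriented tree $T$ has subtrees $T_0\supseteq T_1\supseteq\cdots\supseteq T_J$, with $J\le\log\log k$, such that
\begin{itemize}
\item $T_0$ has at most $\ell$ leaves, and $u(T)\le u(T_0)+O(k)$;
\item $T_J$ is a path, possibly with one vertex; and
\item for $0\le i<J$, $T_i$ is obtained from $T_{i+1}$ by adding an out-forest and an in-forest, each a union of at most $\ell$ edge-disjoint directed paths,
and then adding at most $\ell$ tails.
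\end{itemize}
\end{thm}
\Proof
While the tree has more than $\ell$ leaves, delete all its leaves; and let $T_0$ be the result. By \ref{costs}, a round that deletes $w>\ell$ leaves costs
$O(w)$, and so $u(T)\le u(T_0)+O(k)$.

Suppose that $T_i$ has been defined and is not a path. A {\em leg} of $T_i$ is a path $p_0\cdots p_m$ from a leaf $p_0$ to the nearest vertex $p_m$ of degree
at least three. Obtain $T_{i+1}$ by deleting $p_0,\ldots,p_{m-1}$ from each leg. Every leaf of $T_{i+1}$ is an end of at least two legs of $T_i$, so
$T_{i+1}$ has at most half as many leaves as $T_i$. Hence we reach a path after at most $\log\ell$ steps.

There are at most $\ell$ legs at each step. A leg with no turn is a directed path. If $t$ is the largest turn of a leg $p_0\cdots p_m$, then the leg is the
union of the directed path $p_{t+1}\cdots p_m$, possibly of length zero, and the tail $p_0\cdots p_{t+1}$. These directed paths form the required out-forest and
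in-forest. This proves \ref{prune}.~\bbox

\noindent{\bf Proof of \ref{trees}.\ \ }
Let $T$ have $k$ vertices, let $T_0,\ldots,T_J$ be as in \ref{prune}, and let $s=\lceil\sqrt{\log\log k}\,\rceil$.
\step{1}{Let $0\le i<j\le J$ with $j-i\le s$, and let $n=|V(T_i)|-|V(T_j)|$. Then
$$u(T_i)\le u(T_j)+O\bigl(k+rs(n+(\log k)^2)\bigr).$$}%
There is a chain of trees $T_i=H_0\supseteq H_1\supseteq\cdots\supseteq H_q=T_j$, where each $H_{p-1}$ is obtained from $H_p$ by adding an out-forest, an
in-forest or a tail, as in \ref{prune}. There are at most $2s$ forests, and at most $s\ell$ tails, and together they have $n$ edges.

Let $G$ be a digraph, and $G_0=G$. For $p=1,\ldots,q$ we choose $K_p\subseteq V(G_{p-1})$ and put $G_p=G_{p-1}\setminus K_p$, as follows.
\begin{itemize}
\item If $H_{p-1}$ is obtained from $H_p$ by adding a tail, let $K_p$ be given by \ref{costs} applied to $G_{p-1}$.
\item If it is obtained by adding an out-forest, let $K_p$ be given by \ref{forests} applied to $G_{p-1}$, with parameters $k,n,\ell$. For an in-forest, do
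the same with all edges reversed.
\end{itemize}
The sum of the numbers $\chi(K_p)$ is $O(rs(n+(\log k)^2))$. Let $L$ be the set of vertices of $G_q$ whose indegree or outdegree in $G_q$ is at most $k+2$.
Then $\chi(L)\le 4k+10$. It therefore suffices to show that every copy of $T_j$ in $G_q\setminus L$ extends to a copy of $T_i$ in $G$.

Suppose that it has been extended to a copy of $H_p$ in $G_p$, with vertex set $S$, where $p\ge 1$. We must extend it to a copy of $H_{p-1}$ in $G_{p-1}$.
For a tail, this is immediate from the choice of $K_p$. For a forest $F$, observe that the images of the vertices of $T_j$ have indegree and outdegree more than
$k+2$ in $G_q$, and hence in $G_p$. There are at most $n-|E(F)|$ other vertices in $S$, and $|S|+|E(F)|\le k$. So the hypotheses of \ref{forests} hold, and the
copy extends. This proves (1).

\bigskip

Since $J\le s^2$, we can pass from $T_J$ to $T_0$ by at most $s$ applications of (1), and the corresponding values of $n$ sum to at most $k$. Also
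$u(T_J)\le 2k$ by \ref{paths}. Hence
$$u(T)\le u(T_0)+O(k)=O\bigl(sk+rsk+rs^2(\log k)^2\bigr)=O(rsk).$$
In view of \ref{logstar}, this proves \ref{trees}.~\bbox

\noindent{\bf Proof of \ref{extremes}.\ \ }
Again let $T_0,\ldots,T_J$ be as in \ref{prune}. Suppose first that $T$ is an arborescence; we may assume that it is an out-forest. Then $T_0$ is an
out-forest with one root, and is a union of at most $\ell$ edge-disjoint directed paths. Apply \ref{forests} with $n=k$. If some vertex $v$ is not in $K$,
then taking $S=\{v\}$ gives a copy of $T_0$. Thus $u(T_0)=O(rk)$, and the first statement follows from \ref{prune} and \ref{logstar}.

Now suppose that every directed path of $T$ has length at most $k/(\log k)^2$. Each of the forests in \ref{prune} has at most $\ell$ vertices at any given
distance from its roots. So it can be added in at most $k/(\log k)^2$ rounds of at most $\ell$ leaves each, and by \ref{costs} it costs $O(k/\log k)$. There
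are at most $2J$ such forests. The tails cost $O(k+J\ell\log k)$ altogether, and $u(T_J)\le 2k$. Consequently $u(T)=O(k)$. This proves
\ref{extremes}.~\bbox

\end{document}
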